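\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16cm,top=2.5cm,bottom=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\Trf}{\Tr^{\flat}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\bR}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\wR}{\widetilde R}

\begin{document}

\title[The Fried conjecture for Reeb flows]{Analytic torsion, dynamical zeta functions, and the Fried conjecture for Reeb flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

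\begin{abstract}
We show that the dynamical zeta function of an arbitrary Reeb flow on a closed $3$-manifold, twisted by a unitarily flat vector bundle, is holomorphic in the right half-plane. No hyperbolicity is assumed. If the bundle is acyclic and the periodic points have measure zero, the modulus of this function has a limit at zero. The limit is the analytic torsion multiplied by a determinant built from the asymptotic linking form on flow-invariant $L^2$-sections. In particular, Fried's formula holds whenever there is no nonzero invariant section.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article relates the analytic torsion of a closed $3$-manifold to the closed orbits of a Reeb flow on it, with no hyperbolicity or symmetry assumption on the flow.

The analytic torsion is due to Ray and Singer \cite{RS}, and it equals the Reidemeister torsion by the theorem of Cheeger \cite{Ch} and M\"uller \cite{Mu}. Milnor \cite{Mi} expressed the torsion of a mapping torus as a Lefschetz zeta function, and Fried \cite{F86} found a similar formula for geodesic flows on hyperbolic manifolds. In \cite{F87}, Fried used the Fuller index \cite{Fu} to attach a formal zeta function to a nonsingular flow, and asked when its value at zero is the torsion.

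For locally symmetric spaces, the answer was given by Moscovici--Stanton \cite{MS} and Shen \cite{Sh}. The article \cite{Sh} also contains a formal argument on the loop space, which suggests that such a formula does not depend on symmetry. For Anosov flows, the zeta function is meromorphic \cite{GLP,DZ16}, and its behaviour at zero is studied in \cite{SM,DZ17,DGRS,CD,BS,HT}. Becker and Lawton \cite{BL} showed that the uncorrected formula can fail for geodesic flows of nearly hyperbolic metrics. Pseudo-Anosov flows are treated in \cite{JZ}, and Reeb flows of Seifert CR manifolds in \cite{RuS}.

These results use symmetry, a global cross section, or hyperbolicity. A Reeb flow need have none of them: chaotic regions may coexist with elliptic islands, and no exponential bound on the number of closed orbits is available. To our knowledge, it was not known that its zeta function is defined on any open set.

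\subsection{The analytic torsion}
Let $M$ be a closed connected $3$-manifold with a smooth contact form $\alpha$. Let $\omega=d\alpha$, let $X$ be the Reeb vector field, and let $\varphi_t$ be its flow. The invariant form $dv=\alpha\wedge\omega$ orients $M$. We fix a Riemannian metric such that $|\alpha|=1$ and $*\alpha=\omega$.

Let $F$ be a unitarily flat vector bundle on $M$ with holonomy $\rho$, and let $\Box_i$ be the Hodge Laplacian on $\Omega^i(M,F)$. With $\det'$ the zeta regularized product of the nonzero eigenvalues, the analytic torsion is
\begin{equation}\label{eq:T}
T(F)=\prod_{i=1}^3{\det}'(\Box_i)^{(-1)^ii/2}={\det}'(\Box_1)^{1/2}\,{\det}'(\Box_0)^{-3/2}.
\end{equation}

\subsection{The dynamical zeta function}
For a closed orbit $\gamma$, possibly iterated, we denote by $\ell_\gamma$ its period, by $m_\gamma$ its multiplicity, and by $P_\gamma$ its linearized Poincar\'e map. The form $\alpha$ is \emph{nondegenerate} if $\det(1-P_\gamma)\neq0$ for all $\gamma$. Such forms are dense for the $C^\infty$ topology. In this case, put $\epsilon_\gamma=\operatorname{sign}\det(1-P_\gamma)$.

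Fix $\chi\in C^\infty(\bR,[0,1])$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\begin{equation}\label{eq:zeta}
\Xi_F(\sigma)=\lim_{T\to\infty}\sum_\gamma\chi(\ell_\gamma-T)\frac{\epsilon_\gamma}{m_\gamma}\Tr[\rho(\gamma)]e^{-\sigma\ell_\gamma},\qquad \zeta_F(\sigma)=\exp\Xi_F(\sigma).
\end{equation}
The weight $\epsilon_\gamma/m_\gamma$ is the Fuller index. The cutoff can be dropped wherever the series converges absolutely.

\subsection{The asymptotic linking operator}\label{sec:link}
Let $\cI_F\subset L^2(M,F)$ be the space of sections which are parallel along the flow, and let $E_0$ be the orthogonal projection on $\cI_F$. If $u\in\cI_F$, the $2$-form $u\omega$ is closed. Assume that $H^\cdot(M,F)=0$. We define a self-adjoint operator $\Lambda_F$ on $\cI_F$ by
\[
\langle\Lambda_Fu,u'\rangle=\int_M\langle\beta\wedge u'\omega\rangle,\qquad d\beta=u\omega .
\]
This is a twisted version of Arnold's asymptotic linking form \cite{Ar}.

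We have $\Lambda_F=E_0G_0E_0$, where $G_0u=i_X*d\,\Box_1^{-1}(u\alpha)$. Let $G_0^{[r]}$ be the smoothing operator obtained by multiplying the kernel of $G_0$ by $1-\chi(d(x,y)/r-1)$. Set
\begin{equation}\label{eq:detL}
\det(1-\Lambda_F)=\lim_{r\to0}\det\big(1-E_0G_0^{[r]}E_0\big).
\end{equation}
We will show that this limit exists if the periodic points have measure zero. It is the usual determinant if $\cI_F$ is finite dimensional.

If $M$ is a rational homology sphere and $F=\bC$, then $G_0$ is still defined, and $G_01=1$. We define $\det(1-\Lambda^\circ)$ by \eqref{eq:detL}, after subtracting from $G_0$ the projection on the constants.

\subsection{The main results}
\begin{thm}\label{thm:1}
If $\alpha$ is nondegenerate, the limit in \eqref{eq:zeta} exists for $\Re(\sigma)\gg1$ and is independent of $\chi$. The function $\zeta_F$ extends holomorphically to $\Re(\sigma)>0$.

Let $\alpha$ be any contact form, and let $\alpha_j$ be nondegenerate forms converging to $\alpha$ in $C^\infty$. Then their zeta functions converge locally uniformly on $\Re(\sigma)>0$, and the limit depends only on $\alpha$ and $F$.
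\end{thm}

We take this limit as the definition of $\zeta_F$ for a degenerate form, just as the Fuller index is defined by perturbation. The half-plane is optimal. Indeed, for an irrational ellipsoid, $\zeta_\bC(\sigma)=\prod_{i=1,2}(1-e^{-\sigma\ell_i})^{-1}$ has poles on the imaginary axis.

\begin{thm}\label{thm:2}
Assume that the periodic points have measure zero and that $H^\cdot(M,F)=0$. Then
\begin{equation}\label{eq:main}
\lim_{\sigma\to0^+}|\zeta_F(\sigma)|=T(F)\,\big|\det(1-\Lambda_F)\big| .
\end{equation}
In particular, if $\cI_F=0$, Fried's formula $\lim_{\sigma\to0^+}|\zeta_F(\sigma)|=T(F)$ holds.
\end{thm}

The periodic points have measure zero if $\alpha$ is nondegenerate, and also if the flow is ergodic. An acyclic $F$ satisfies $\cI_F=0$ if, for example, it is trivialized by a finite connected cover on which the flow is ergodic.

\begin{thm}\label{thm:3}
Assume that the periodic points have measure zero and that $M$ is a rational homology sphere. Then
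\begin{equation}\label{eq:qhs}
\lim_{\sigma\to0^+}\sigma^2|\zeta_\bC(\sigma)|=\frac{|H_1(M,\mathbf Z)|}{\int_M\alpha\wedge d\alpha}\,\big|\det(1-\Lambda^\circ)\big| .
\end{equation}
If the flow is ergodic, the last factor is $1$.
\end{thm}

For Anosov flows, the exponent $2$ was obtained by Dyatlov--Zworski \cite{DZ17}. For an ergodic flow with exactly two simple closed orbits, both elliptic and nondegenerate with all their iterates, \eqref{eq:qhs} reads $\vol(M)=|H_1(M,\mathbf Z)|\ell_1\ell_2$. This agrees with the identity proved in \cite{CHHL} by embedded contact homology. The determinant in \eqref{eq:qhs} cannot be omitted in general, see Remark \ref{re:toric}.

\begin{cor}\label{cor:surf}
Let $\Sigma$ be a closed oriented surface of genus at least $2$ with a smooth metric of nonpositive curvature, and let $F$ be a unitarily flat vector bundle on its unit tangent bundle. Choose one closed geodesic $\gamma$ in each primitive free homotopy class. Then
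\[
\prod_\gamma\det\big(1-\rho(\gamma)e^{-\sigma\ell_\gamma}\big)
\]
extends holomorphically to $\Re(\sigma)>0$. If $F$ is acyclic, this extension satisfies \eqref{eq:main}.
\end{cor}

Our results concern only dimension three, unitary holonomy, and the modulus of $\zeta_F$ at zero. The case of nonpositive curvature in higher dimensions is not addressed.

\subsection{An elliptic complex}
Let us explain the idea of the proof. Formally, $\zeta_F(\sigma)$ is the torsion of $d+\sigma\alpha\wedge$, computed with the homotopy $i_X(L_X+\sigma)^{-1}$. At $\sigma=0$, this point of view appears in \cite{HKS,CD,BS}. For $\sigma\neq0$, however, the square of $d+\sigma\alpha\wedge$ is $\sigma\omega$.

This curvature can be removed. If $E_\sigma=\sigma(\nabla^F_X+\sigma)^{-1}$, then
\[
\Omega^0(M,F)\xrightarrow{\ d+\sigma\alpha\ }\Omega^1(M,F)\xrightarrow{\ d+\sigma\alpha-\omega E_\sigma i_X\ }\Omega^2(M,F)\xrightarrow{\ d+\sigma\alpha\ }\Omega^3(M,F)
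\]
is a complex. It involves the resolvent of the flow only on sections of $F$, where the flow is unitary. It is therefore a bounded perturbation of the de Rham complex on the whole half-plane $\Re(\sigma)>0$. As $\sigma\to0$, the mean ergodic theorem gives $E_\sigma\to E_0$ strongly. Theorem \ref{thm:det} identifies $\zeta_F$ with a regularized torsion of this complex.

Two earlier constructions are related to ours. One is the contact complex of Rumin \cite{Ru,RuS}. The other is the kneading determinant of Baladi--Ruelle \cite{BR} and Baillif \cite{Ba}, which expresses a weighted Lefschetz zeta function of a map through an inverse of $d$. As in \cite{Sh}, the continuation and the value at zero are both read off from a determinant formula.

\subsection{The organization of the article}
Section \ref{sec:ell} introduces a family of elliptic operators. Section \ref{sec:tr} studies traces of pseudodifferential operators composed with the flow. In Section \ref{sec:det}, we prove the determinant formula for nondegenerate forms. The main results are deduced in Section \ref{sec:proof}.

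We write $\Psi^m$ for the classical pseudodifferential operators of order $m$, $\det_p$ for the regularized Fredholm determinants \cite{Si}, and a dot for $\partial/\partial\sigma$. Elements of $\Psi^{-2}$ are Hilbert--Schmidt. Elements of $\Psi^{-4}$ are trace class and have continuous kernels. When $\alpha_j\to\alpha$, we choose convergent metrics and flow boxes, and we identify the $L^2$-spaces by means of half-densities. All constants below are then uniform in $j$.

\section{An elliptic family associated with a contact form}\label{sec:ell}

In this section, $\alpha$ is any contact form. Subsection \ref{sec:id} collects algebraic identities, Subsection \ref{sec:D} defines the elliptic family, and Subsection \ref{sec:symb} computes three principal symbols.

\subsection{Algebraic identities}\label{sec:id}
The operator $L=\nabla_X^F$ is skew-adjoint on $L^2(M,F)$. For $\Re(\sigma)>0$, put
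\[
R_\sigma=(L+\sigma)^{-1}=\int_0^\infty e^{-t(L+\sigma)}dt,\qquad E_\sigma=\sigma R_\sigma,\qquad S_\sigma=\Box_0+\sigma^2 .
\]
Let $\iota=i_X:\Omega^1(M,F)\to\Omega^0(M,F)$, so that $\iota^*u=u\alpha$. The operator $\Pi=1-\iota^*\iota$ projects on the \emph{horizontal} $1$-forms. Put $J\beta=*(\alpha\wedge\beta)$. Then $J^*=-J$, $J^2=-\Pi$ and $\iota J=0$.

Let $L_1=L_X$ and $L_2=*L_X*$, both acting on $\Omega^1(M,F)$. They commute with $\Pi$, and $JL_1=L_2J$. Set
\[
d_\sigma=d+\sigma\iota^*:\Omega^0\to\Omega^1,\quad \delta_\sigma=d^*+\sigma\iota:\Omega^1\to\Omega^0,\quad C_\sigma=*d+\sigma J:\Omega^1\to\Omega^1 .
\]

\begin{prop}
The following identities hold:
\begin{align}
&\iota d_\sigma=L+\sigma,&&\delta_\sigma\iota^*=\sigma-L,&&\delta_\sigma d_\sigma=S_\sigma,\label{eq:i1}\\
&C_\sigma d_\sigma=\sigma\iota^*,&&\delta_{-\sigma}C_\sigma=-\sigma\iota,&&C_\sigma\iota^*=\iota^*-Jd,\label{eq:i2}\\
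&\Pi C_\sigma=J(L_1+\sigma)-Jd\iota,&&L_1d=dL,&&\delta_\sigma L_2=L\delta_\sigma.\label{eq:i3}
\end{align}
\end{prop}
\begin{proof}
Equation \eqref{eq:i1} follows from $L^*=-L$. The first and third identities in \eqref{eq:i2} follow from $d(u\alpha)=du\wedge\alpha+u\omega$. For real $\sigma$, we have $C_\sigma^*=C_{-\sigma}$, so the second identity is an adjoint of the first. Since $\Pi*=Ji_X$ on $2$-forms, the first identity in \eqref{eq:i3} is Cartan's formula. The last one holds because $\delta_\sigma=-*(d-\sigma\alpha\wedge)*$ and because $\alpha$ and $dv$ are invariant.
\end{proof}

\subsection{The operator $D_\sigma$}\label{sec:D}
On $\Omega^1(M,F)\oplus\Omega^0(M,F)$, set
\[
D_\sigma=\begin{pmatrix}C_\sigma&d_{-\sigma}\\ \delta_\sigma&0\end{pmatrix}=D_0+\sigma c,\qquad c=\begin{pmatrix}J&-\iota^*\\ \iota&0\end{pmatrix}.
\]
For real $\sigma$, we have $D_\sigma^*=D_{-\sigma}$. Put $\Box=\Box_1\oplus\Box_0$. Then
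\begin{equation}\label{eq:H}
H_\sigma:=D_{-\sigma}D_\sigma=\Box+\sigma V+\sigma^2,\qquad V=\begin{pmatrix}L_1+L_1^*&-\iota^*\\-\iota&0\end{pmatrix}.
\end{equation}
The upper left entry is the usual formula for the Witten Laplacian, and the others follow from \eqref{eq:i1} and \eqref{eq:i2}. The operator $V$ has order zero.

Thus $D_\sigma$ is elliptic, and $Q_\sigma=D_\sigma^{-1}\in\Psi^{-1}$ is meromorphic on $\bC$ with finite rank poles. For real $|\sigma|\gg1$, we have $\|Q_\sigma\|\le2/|\sigma|$. We fix a large $\sigma_0>0$ and define the entire function
\begin{equation}\label{eq:cD}
\cD(\sigma)={\det}_4(D_\sigma Q_{\sigma_0}),\qquad\text{so that}\qquad \partial_\sigma^4\log\cD=\Tr[\partial_\sigma^3(cQ_\sigma)].
\end{equation}

From now on we often omit the subscript $\sigma$, and we index the blocks of $Q$ by the degrees of the forms. Set
\[
G=\iota Q_{11}\iota^*,\qquad Y=L+\sigma-\sigma G .
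\]
If $F$ is acyclic, then $Q_0=D_0\Box^{-1}$, so $G_0$ is the operator of Subsection \ref{sec:link}.

\begin{prop}
If $\Re(\sigma)>0$ and $D_\sigma$ is invertible, then
\begin{align}
&Q_{11}d_{-\sigma}=0,\qquad Q_{11}C_\sigma+(d_\sigma-\sigma Q_{11}\iota^*)S^{-1}\delta_\sigma=1,\label{eq:q1}\\
&C_\sigma Q_{11}+d_{-\sigma}S^{-1}(\delta_{-\sigma}+\sigma\iota Q_{11})=1,\label{eq:q2}\\
&\iota Q_{10}=YS^{-1},\qquad Q_{01}\iota^*=-S^{-1}Y,\label{eq:q3}\\
&\iota Q_{11}Jd=G-1+YS^{-1}(\sigma-L),\label{eq:q4}\\
&\iota Q_{11}JQ_{11}\iota^*=-\dot G-GS^{-1}Y-YS^{-1}G.\label{eq:q5}
\end{align}
\end{prop}
\begin{proof}
We have $Q_{11}d_{-\sigma}=0$, $Q_{11}C_\sigma+Q_{10}\delta_\sigma=1$ and $C_\sigma Q_{11}+d_{-\sigma}Q_{01}=1$. Compose the second relation with $d_\sigma$ on the right, and the third with $\delta_{-\sigma}$ on the left. By \eqref{eq:i1} and \eqref{eq:i2},
\[
Q_{10}=(d_\sigma-\sigma Q_{11}\iota^*)S^{-1},\qquad Q_{01}=S^{-1}(\delta_{-\sigma}+\sigma\iota Q_{11}).
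\]
This gives \eqref{eq:q1}--\eqref{eq:q3}. Since $Jd=\iota^*-C_\sigma\iota^*$, \eqref{eq:q4} follows from \eqref{eq:q1}. Finally, \eqref{eq:q5} follows from $\dot Q=-QcQ$ and \eqref{eq:q3}.
\end{proof}

\subsection{Principal symbols}\label{sec:symb}
All the operators of order $-2$ considered below have principal symbols which are even in $\xi$ and scalar on $F$. For such an operator $K$, let $\res K(x)$ be the mean value of its principal symbol on the unit circle of the plane
\[
X^\perp=\{\xi\in T_x^*M:\xi(X)=0\}.
\]
For $t\ge0$, put
\begin{equation}\label{eq:B}
B_t=e^{tL}\,\iota Q_{11}\,e^{-tL_2}\,\Pi d\,S^{-1}.
\end{equation}
Since pseudodifferential operators are invariant under diffeomorphisms, $B_t\in\Psi^{-2}$. Each seminorm of $B_t$ grows at most exponentially in $t$, at a rate independent of $\sigma$.

\begin{prop}\label{prop:symb}\
\begin{enumerate}
\item We have $G\in\Psi^{-2}$, $\res G=0$ and $\dot G\in\Psi^{-3}$. As $\sigma\to+\infty$, the Hilbert--Schmidt norm of $G_\sigma$ is $O(\sigma^{-1/2})$.
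\item We have $\res B_t=0$ and $B_0\in\Psi^{-3}$. If $\varphi_tx=x$ and $d\varphi_t(x)=1$, the principal symbol of $B_t$ at $x$ vanishes on $X^\perp$.
\item On horizontal forms, $\Pi Q_{11}J=(\sigma-L_1)K+K'$ with $K,K'\in\Psi^{-2}$. The principal symbol of $K$ is $|\xi|^{-2}$, and $\res K'$ is traceless.
\end{enumerate}
\end{prop}
\begin{proof}
Put $N_i=(\Box_i+1)^{-1}$. By \eqref{eq:H}, $Q_{11}\equiv N_1C_{-\sigma}\equiv C_{-\sigma}N_1$ modulo $\Psi^{-3}$. Since $\iota J=0$,
\begin{equation}\label{eq:comm}
\iota N_1J=N_0(\Box_0\iota-\iota\Box_1)N_1J\in\Psi^{-3}.
\end{equation}
The principal symbol of this operator is $\beta\mapsto-2i\langle J\beta,\nabla_\xi\alpha\rangle|\xi|^{-4}$.

(1) By \eqref{eq:i2}, $G\equiv\iota N_1\iota^*-\iota N_1Jd$ modulo $\Psi^{-3}$. The right-hand side does not depend on $\sigma$, and its principal symbol is
\[
|\xi|^{-2}-2\langle J\xi,\nabla_\xi\alpha\rangle|\xi|^{-4}.
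\]
If $e_1,e_2$ is an oriented orthonormal basis of $\ker\alpha$, the mean value of $2\langle J\xi,\nabla_\xi\alpha\rangle$ on the unit circle is $d\alpha(e_1,e_2)=1$. Hence $\res G=0$.

Let $N=(\Box+\sigma^2)^{-1}$. By \eqref{eq:H}, $Q=ND_{-\sigma}-\sigma NVQ$. Using \eqref{eq:comm} with the blocks of $N$, we write $G$ as a sum of three terms, each a product of a block of $N$ with uniformly bounded operators. The Hilbert--Schmidt norm of $N$ is $O(\sigma^{-1/2})$.

(2) Let $A$ be the action of the flow on horizontal covectors. Then $e^{-tL_2}$ acts on them by $JAJ^{-1}$. The principal symbol of $\iota Q_{11}$ is $i\langle J\xi,\cdot\rangle|\xi|^{-2}$. So on the unit circle of $X^\perp$, with angular coordinate $\vartheta$, the principal symbol of $B_t$ is
\[
\frac{\langle A\xi,AJ\xi\rangle}{|A\xi|^2}=\frac{\partial}{\partial\vartheta}\log|A\xi| .
\]
Its mean value is zero, and it vanishes if $A=1$. By \eqref{eq:i1} and \eqref{eq:q1}, $B_0=G(\sigma-L)S^{-1}\in\Psi^{-3}$.

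(3) Take $K=-JN_1J$. By \eqref{eq:i3},
\[
K'\equiv(L_1-L_2)K-Jd\,\iota N_1J\pmod{\Psi^{-3}} .
\]
On horizontal forms, $L_1-L_2=[L_1,J]J^{-1}$ is an endomorphism which anticommutes with $J$, so it is traceless. On the unit circle of $X^\perp$, the trace of the principal symbol of the second term is $2\langle\xi,\nabla_\xi\alpha\rangle$. Its mean value is $\operatorname{div}X=0$.
\end{proof}

\section{Traces along the flow}\label{sec:tr}

The operator $E_\sigma G_\sigma$ is Hilbert--Schmidt, but it need not be trace class. In Subsection \ref{sec:adm}, we use the identity $\res G=0$ to define its trace. The associated determinant is studied in Subsection \ref{sec:Det}. Subsection \ref{sec:flat} deals with nondegenerate forms.

\subsection{Admissible kernels}\label{sec:adm}
Cover $M$ by finitely many flow boxes, with coordinates $(p,s)\in\bR^2\times\bR$ in which $X=\partial_s$. We trivialize $F$ on each box by parallel sections. Choose $t_0>0$ such that every orbit segment of length $4t_0$ is embedded in a box. For nearby points $x,y$, write $x-y=w=(v,w_3)\in\bR^2\times\bR$.

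An operator $K$ is \emph{admissible} if its kernel is continuous away from the diagonal and satisfies, near the diagonal,
\begin{equation}\label{eq:adm}
|K(x,y)|\le C\left(\frac{|v|}{|w|^2}+\big|\log|w|\big|\right).
\end{equation}
Let $\|K\|_{\rm ad}$ be the sum of the best constant $C$ and of the supremum of the kernel outside a fixed neighbourhood of the diagonal. Since $\int_\bR|v|\,|w|^{-2}dw_3\le\pi$, we have for all $x,y\in M$,
\begin{equation}\label{eq:orb}
\int_0^1\big(|K(\varphi_tx,y)|+|K(x,\varphi_ty)|\big)dt\le C\|K\|_{\rm ad}.
\end{equation}

Elements of $\Psi^{-3}$ are admissible. If $K\in\Psi^{-2}$, then
\begin{equation}\label{eq:hom}
K(x,y)=k(y,w)+O(|\log|w||),
\end{equation}
where $k$ is the inverse Fourier transform of the principal symbol. The function $k$ is homogeneous of degree $-1$ in $w$, and its value at $w=(0,\pm1)$ is $\res K(y)/4\pi$. Therefore
\begin{equation}\label{eq:resadm}
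K(x,y)-\frac{\res K(y)}{4\pi|w|}\quad\text{satisfies \eqref{eq:adm}.}
\end{equation}
By Proposition \ref{prop:symb}, $G$ and $B_t$ are admissible. Moreover $\|B_t\|_{\rm ad}\le Ce^{C_0t}$, where $C_0$ does not depend on $\sigma$.

Let $U_t(x)$ be the parallel transport along the flow from $\varphi_{-t}x$ to $x$. For an admissible operator $K$ on sections of $F$, set
\[
\tau_K(t)=\int_M\Tr\big[U_t(x)K(\varphi_{-t}x,x)\big]dv(x).
\]
Since $U_t$ is unitary, \eqref{eq:orb} gives $\int_T^{T+1}|\tau_K|dt\le C\|K\|_{\rm ad}$, \emph{uniformly in $T$}. For $\Re(\sigma)>0$, we can thus define
\[
\Trf[E_\sigma K]=\sigma\int_0^\infty e^{-\sigma t}\tau_K(t)dt .
\]
This is the usual trace if $K$ is smoothing.

\subsection{A regularized determinant}\label{sec:Det}
Put
\[
\Det(1-E_\sigma G_\sigma)={\det}_2(1-E_\sigma G_\sigma)\exp\big(-\Trf[E_\sigma G_\sigma]\big).
\]

\begin{prop}\label{prop:hol}
The function $\cD(\sigma)\Det(1-E_\sigma G_\sigma)$ is holomorphic on $\Re(\sigma)>0$.
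\end{prop}
\begin{proof}
Only the poles of $Q$ need attention. Near such a pole, choose operators $W_1,W_2$ with smooth kernels, from and to some $\bC^k$, such that $D_\sigma+W_1W_2$ has an inverse $\widehat Q$. Put $\mu=1-W_2\widehat QW_1$. Then $Q=\widehat Q+\widehat QW_1\mu^{-1}W_2\widehat Q$, and $\cD/\det\mu$ is holomorphic. Extend $\iota$ by zero on $\Omega^0(M,F)$. The Schur complement formula gives
\[
\det\mu\cdot\Det(1-EG)=\Det\begin{pmatrix}1-E\iota\widehat Q\iota^*&-E\iota\widehat QW_1\\-W_2\widehat Q\iota^*&\mu\end{pmatrix}.
\]
Here the usual trace is used on $\bC^k$. The formula applies because all entries other than the first have finite rank and $\Trf$ is the usual trace on smoothing terms. The right-hand side is holomorphic.
\end{proof}

\begin{prop}\label{prop:ret}
Assume that the periodic points of $\varphi_t$ have measure zero.
\begin{enumerate}
\item If $\sigma>0$ and $D_\sigma$ is invertible, then $\Det(1-E_\sigma G_\sigma)$ is continuous at $\alpha$ as a function of the contact form.
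\item If $G_\sigma$ is holomorphic at $\sigma=0$, then
\[
\lim_{\sigma\to0^+}\Det(1-E_\sigma G_\sigma)=\lim_{r\to0}\det\big(1-E_0G_0^{[r]}E_0\big),
\]
and both limits exist.
\end{enumerate}
\end{prop}
\begin{proof}
In both situations, $E_\sigma$ converges strongly. In the second one, this is the mean ergodic theorem. Also $G_\sigma$ converges in the Hilbert--Schmidt norm, hence so does $E_\sigma G_\sigma$. So $\det_2$ converges, and it remains to study the trace.

Let $\mathcal T_r(x)$ be the closed $r$-neighbourhood of $\varphi_{[-t_0,t_0]}(x)$. Put
\[
n(r,\sigma)=\sigma\int_{2t_0}^\infty e^{-\sigma t}\vol\{x:\varphi_{-t}x\in\mathcal T_r(x)\}\,dt .
\]
For an admissible $K$, for small $r$, and for $\sigma>0$ in a bounded set, we claim that
\begin{equation}\label{eq:ret}
\big|\Trf[E_\sigma(K-K^{[r]})]\big|\le C\|K\|_{\rm ad}\big(r|\log r|+n(Cr,\sigma)\big).
\end{equation}
For small times, $v=0$ in \eqref{eq:adm}, and this gives the first term. Each later passage of the orbit within distance $2r$ of $x$ contributes $O(\|K\|_{\rm ad})$ by \eqref{eq:orb}. During such a passage, the orbit spends a time at least $t_0$ in $\mathcal T_{Cr}(x)$. This gives the second term.

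For fixed $\sigma$, we have $n(r,\sigma)\to0$ as $r\to0$, because $\varphi_{-t}x\in\mathcal T_0(x)$ with $t\ge2t_0$ forces $x$ to be periodic. If $\alpha_j\to\alpha$, then $\limsup_jn_j(r,\sigma)\le n(2r,\sigma)$. Since $\Tr[E_\sigma G_\sigma^{[r]}]$ is continuous in the contact form, we get (1).

By Birkhoff's theorem, almost every backward orbit equidistributes towards an invariant probability measure $\mu_x$. Since $\mathcal T_r(x)$ is closed,
\[
\limsup_{\sigma\to0}n(r,\sigma)\le\int_M\mu_x(\mathcal T_r(x))\,dv(x).
\]
A finite invariant measure gives no mass to a nonperiodic orbit. Hence the right-hand side tends to $0$ with $r$. Moreover $\Tr[E_\sigma G_0^{[r]}]\to\Tr[E_0G_0^{[r]}]$ and $\|G_\sigma-G_0\|_{\rm ad}=O(\sigma)$. By \eqref{eq:ret}, the limits of $\Trf[E_\sigma G_\sigma]$ as $\sigma\to0$ and of $\Tr[E_0G_0^{[r]}]$ as $r\to0$ exist and are equal. Since $G_0^{[r]}\to G_0$ in the Hilbert--Schmidt norm, (2) follows.
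\end{proof}

\subsection{Flat traces for nondegenerate forms}\label{sec:flat}
Assume that $\alpha$ is nondegenerate. For $\eta\in C_c^\infty(0,\infty)$, put $\widehat\eta(L)=\int\eta(t)e^{-tL}dt$, and define $\widehat\eta(L_1)$, $\widehat\eta(L_2)$ in the same way. Note that $L\widehat\eta(L)=\widehat{\eta'}(L)$.

By nondegeneracy, the wave front relation of these operators does not meet the diagonal of $T^*M\setminus0$. The same holds for their products with pseudodifferential operators. So the flat trace $\Trf$, which is the integral of the kernel over the diagonal, is defined for these products \cite[Section 2]{DZ16}. Approximation by smooth kernels in H\"ormander's topology shows that pseudodifferential factors can be permuted cyclically.

If $K\in\Psi^{-2}$, then $\Trf[\widehat\eta(L)K]=\int\eta\,\tau_K\,dt$. This integral converges absolutely, since $(x,t)\mapsto\varphi_{-t}x-x$ is a submersion near its zeros. The analogous formula holds on $1$-forms, and for a smooth family $K_t$.

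Since $\Tr[P_\gamma^{-1}]-2=-\det(1-P_\gamma)$, Guillemin's formula \cite{Gu}, \cite[Appendix B]{DZ16} gives
\begin{equation}\label{eq:gui}
\mathfrak f(\eta):=\Trf[\widehat\eta(L_1)\Pi]-2\Trf[\widehat\eta(L)]=-\sum_\gamma\frac{\epsilon_\gamma\ell_\gamma}{m_\gamma}\Tr[\rho(\gamma)]\eta(\ell_\gamma).
\end{equation}

The next estimate does not depend on how close the orbits are to being degenerate.

\begin{prop}\label{prop:ibp}
Let $K_1,K_0\in\Psi^{-2}$ act respectively on horizontal $1$-forms and on sections of $F$. Assume that the trace of $\res K_1$ over the horizontal plane equals $\res K_0$. If $T\ge t_0$ and $a$ is supported in $[T,T+2]$, then
\[
\big|\Trf[\widehat a(L_1)K_1]-\Trf[\widehat a(L)K_0]\big|\le Ce^{C_0T}\|a\|_{C^1},
\]
where $C_0$ depends only on the flow.
\end{prop}
\begin{proof}
By a partition of unity, we may assume that $x=(p,s)$ and $\varphi_{-t}x$ lie in the same flow box. Write $\varphi_{-t}x-x=w=(v,w_3)$. Locally, $v$ depends only on $p$, and $\partial_tw_3=-1$. The derivatives of $w$ of order at most two are $O(e^{C_0T})$. In the frame $dp_1,dp_2$, the operator $e^{-tL_1}$ acts by $1+(\partial v/\partial p)^t$, tensored with the locally constant matrix $U_t$.

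By \eqref{eq:orb} and \eqref{eq:resadm}, we may replace the kernels by $\res K_i/4\pi|w|$. The term coming from the identity matrix cancels by hypothesis. What remains is a sum of integrals
\[
\int a(t)\,\psi(x,t)\,\frac{\partial_{p_i}v_j}{|w|}\,dx\,dt,\qquad\|\psi\|_{C^1}=O(e^{C_0T}).
\]
The vector field $Z_i=\partial_{p_i}+(\partial_{p_i}w_3)\partial_t$ annihilates $w_3$. Hence
\[
\frac{\partial_{p_i}v_j}{|w|}=Z_i\Big(\frac{v_j}{|w|}\Big)+\frac{v_j\,\langle v,\partial_{p_i}v\rangle}{|w|^3}.
\]
We integrate the first term by parts, using that $v_j/|w|$ is bounded. The second term is $O(e^{C_0T}|v|/|w|^2)$, and we estimate it as in \eqref{eq:orb}. Enlarging $C_0$ gives the result.
\end{proof}

\section{A determinant formula for the dynamical zeta function}\label{sec:det}

Throughout this section, $\alpha$ is nondegenerate. We establish the following result, in which $\det$ is the zeta regularized determinant.

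\begin{thm}\label{thm:det}
The limit \eqref{eq:zeta} exists for $\Re(\sigma)\gg1$, and there is a polynomial $P$ of degree at most $3$ such that
\begin{equation}\label{eq:det}
\zeta_F(\sigma)=e^{P(\sigma)}\,\frac{\cD(\sigma)\Det(1-E_\sigma G_\sigma)}{\det(S_\sigma)^2}.
\end{equation}
The right-hand side is holomorphic on $\Re(\sigma)>0$. Moreover, there are $b_1,b_3\in\bR$ such that if $\sigma>0$ and $D_\sigma$ is invertible,
\begin{equation}\label{eq:absdet}
|\zeta_F(\sigma)|=e^{b_1\sigma+b_3\sigma^3}\,\frac{\det(H_\sigma)^{1/2}}{\det(S_\sigma)^2}\,\big|\Det(1-E_\sigma G_\sigma)\big| .
\end{equation}
\end{thm}

Subsection \ref{sec:tf} gives a trace formula for compactly supported test functions. We remove the cutoffs in Subsections \ref{sec:res} and \ref{sec:cut}, and we study the polynomial in Subsection \ref{sec:poly}.

\subsection{A trace formula}\label{sec:tf}
Let $\sigma\ge\sigma_0$ be real. For $a\in C_c^\infty(0,\infty)$, set
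\[
\mathfrak a_\sigma(a)=\Trf\big[\widehat a(L_1)\Pi Q_{11}J\big]-2\Trf\big[\widehat a(L)(\sigma-L)S^{-1}\big].
\]

\begin{prop}\label{prop:tf}
If $\eta\in C_c^\infty(0,\infty)$ and $a=\eta'+\sigma\eta$, then
\begin{equation}\label{eq:tf}
\mathfrak f(\eta)=\mathfrak a_\sigma(a)-\int\eta(t)\tau_G(t)dt+\sigma\int\eta(t)\tau_{B_t}(t)dt+\sigma\Tr\big[(\sigma-L)\widehat\eta(L)GS^{-1}\big].
\end{equation}
If $T\ge t_0$, and if $a$ and $\eta$ are arbitrary test functions supported in $[T,T+2]$, then
\begin{equation}\label{eq:exp}
|\mathfrak a_\sigma(a)|\le C_\sigma e^{C_0T}\|a\|_{C^2},\qquad|\mathfrak f(\eta)|\le Ce^{C_0T}\|\eta\|_{C^3}.
\end{equation}
\end{prop}
\begin{proof}
Since $J$ conjugates $L_1$ to $L_2$ on horizontal forms, we have $\Trf[\widehat\eta(L_1)\Pi]=\Trf[\widehat\eta(L_2)\Pi]$. We multiply $\widehat\eta(L_2)\Pi$ on the right by \eqref{eq:q2} and compute the three resulting traces.

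By \eqref{eq:i3}, $\widehat\eta(L_2)\Pi C_\sigma=J\widehat a(L_1)-Jd\,\widehat\eta(L)\iota$. So by cyclicity and \eqref{eq:q4}, the first trace is
\begin{multline*}
\Trf[\widehat a(L_1)\Pi Q_{11}J]+\Trf[\widehat\eta(L)]-\Trf[\widehat\eta(L)G]\\
-\Trf[\widehat a(L)(\sigma-L)S^{-1}]+\sigma\Tr[(\sigma-L)\widehat\eta(L)GS^{-1}].
\end{multline*}
By \eqref{eq:i1}, $\delta_{-\sigma}\Pi d_{-\sigma}=S-(L+\sigma)(\sigma-L)$. So by \eqref{eq:i3}, the second trace is
\[
\Trf[\widehat\eta(L)\delta_{-\sigma}\Pi d_{-\sigma}S^{-1}]=\Trf[\widehat\eta(L)]-\Trf[\widehat a(L)(\sigma-L)S^{-1}].
\]
By \eqref{eq:B}, the third trace is
\[
\sigma\Trf[\iota Q_{11}\widehat\eta(L_2)\Pi dS^{-1}]=\sigma\int\eta(t)\tau_{B_t}(t)dt .
\]
Adding these three expressions gives \eqref{eq:tf}.

Put $b=\sigma a-a'$. By Proposition \ref{prop:symb} (3),
\[
\mathfrak a_\sigma(a)=\Trf[\widehat a(L_1)K']+\Big(\Trf[\widehat b(L_1)K]-\Trf[\widehat b(L)\,2S^{-1}]\Big).
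\]
Proposition \ref{prop:ibp} applies to both terms and gives the first estimate in \eqref{eq:exp}. The second estimate follows from \eqref{eq:tf} with $\sigma=\sigma_0$, since $G$ and $B_t$ are admissible.
\end{proof}

By \eqref{eq:gui} and \eqref{eq:exp}, the limit \eqref{eq:zeta} exists for $\Re(\sigma)>C_0$. It is holomorphic and does not depend on $\chi$. For $\Re(\sigma)\ge C_0+1$,
\begin{equation}\label{eq:decay}
|\Xi_F(\sigma)|\le C(1+|\sigma|)^3e^{-t_0\Re(\sigma)} .
\end{equation}

\subsection{A resolvent identity}\label{sec:res}
Let $\sigma$ be real and large. By Proposition \ref{prop:symb} (1), $Y$ has the bounded inverse $\wR=(1-EG)^{-1}R$, and $\wR=R+\sigma RG\wR$. Set
\begin{gather*}
\cB=\iota Q_{11}(L_2+\sigma)^{-1}\Pi d\,S^{-1}=\int_0^\infty e^{-\sigma t}e^{-tL}B_t\,dt,\\
\Trf[\cB]=\int_0^\infty e^{-\sigma t}\tau_{B_t}(t)dt,\qquad\theta(\sigma)=\int_0^\infty e^{-\sigma t}\tau_{G_\sigma}(t)dt .
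\end{gather*}
Thus $\Trf[E_\sigma G_\sigma]=\sigma\theta(\sigma)$.

\begin{prop}\label{prop:B}
We have
\begin{equation}\label{eq:trB}
\sigma\Trf[\cB]=-\sigma\dot\theta+\partial_\sigma\log{\det}_2(1-EG)-\sigma\Tr[(1+2\sigma R)GS^{-1}].
\end{equation}
\end{prop}
\begin{proof}
We first express $\cB$ through operators on sections of $F$. Take a smooth section $u$, and put $\gamma=d_{-\sigma}S^{-1}u$. Let $\beta$ be the horizontal form such that $J\beta=(L_2+\sigma)^{-1}\Pi\gamma$. It is of class $C^3$ if $\sigma$ is large, and $\cB u=\iota Q_{11}J\beta$.

By \eqref{eq:i3}, $C_\sigma\beta=\gamma+\iota^*f$ for some section $f$. Applying $\delta_{-\sigma}$ gives $(L+\sigma)f=u$. Put $h=S^{-1}\delta_\sigma\beta$ and $y=f-\sigma h$. By \eqref{eq:q1},
\[
\beta=d_\sigma h+Q_{11}\iota^*y .
\]
Since $\iota\beta=0$, we get $(L+\sigma)h=-Gy$. Hence $y=\wR u$ and $h=-RG\wR u$. Now use \eqref{eq:q4}, \eqref{eq:q5} and $(\sigma-L)R=2\sigma R-1$. We obtain
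\[
\cB=-\dot G\wR-GS^{-1}+(1-G)RG\wR-2\sigma YS^{-1}RG\wR .
\]
Equivalently,
\begin{equation}\label{eq:Bid}
\cB+\dot GR-RGR=-(G+\sigma\dot G-\sigma RG)RG\wR-GS^{-1}-2\sigma YS^{-1}RG\wR .
\end{equation}

The operator $YS^{-1}R=S^{-1}+[L,S^{-1}]R-\sigma GS^{-1}R$ is Hilbert--Schmidt. So each term on the right-hand side of \eqref{eq:Bid} is trace class. By cyclicity, $\Tr[YS^{-1}RG\wR]=\Tr[RGS^{-1}]$. Also $\partial_\sigma(EG)=R(G+\sigma\dot G-\sigma RG)$, so that
\[
\partial_\sigma\log{\det}_2(1-EG)=-\sigma\Tr\big[(G+\sigma\dot G-\sigma RG)RG\wR\big].
\]

By \eqref{eq:orb}, the three operators on the left-hand side of \eqref{eq:Bid} have bounded kernels. We claim that these kernels are continuous at $(x,x)$ when $x$ is not periodic.
\begin{itemize}
\item Large times contribute uniformly little.
\item For total times in a compact subset of $(0,\infty)$, the orbit of $x$ stays away from $x$.
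\item Small times contribute uniformly little. For $\dot GR$, this is because $\dot G\in\Psi^{-3}$. For $RGR$, it follows from \eqref{eq:orb} and the double time integral. For $\cB$, it is because $B_0\in\Psi^{-3}$ and $\|B_t-B_0\|_{\rm ad}=O(t)$.
\end{itemize}
Multiply \eqref{eq:Bid} by $e^{-\varepsilon\Box_0}$, take the trace, and let $\varepsilon\to0$. By dominated convergence, the trace of the left-hand side is the integral of its kernel over the diagonal. Since $dv$ is invariant, this integral is
\[
\Trf[\cB]+\int_0^\infty e^{-\sigma t}\big(\tau_{\dot G}(t)-t\,\tau_G(t)\big)dt=\Trf[\cB]+\dot\theta .
\]
This proves \eqref{eq:trB}.
\end{proof}

\subsection{Proof of Equation (\ref{eq:det})}\label{sec:cut}
Let $\sigma$ be real and large. Put $\chi_\varepsilon(t)=1-\chi(t/\varepsilon-1)$, and apply \eqref{eq:tf} to
\[
\eta(t)=\chi_\varepsilon(t)\chi(t-T)e^{-\sigma t},\qquad a(t)=\big(\chi_\varepsilon'(t)+\chi'(t-T)\big)e^{-\sigma t}.
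\]
Let $T\to\infty$ and then $\varepsilon\to0$. By \eqref{eq:gui}, $\mathfrak f(\eta)\to\dot\Xi_F(\sigma)$. By \eqref{eq:exp}, the contribution of $\chi'(t-T)$ to $\mathfrak a_\sigma(a)$ tends to zero. Also $(\sigma-L)\widehat\eta(L)\to2\sigma R-1$ strongly. Hence the limit
\[
A(\sigma)=\lim_{\varepsilon\to0}\mathfrak a_\sigma(\chi_\varepsilon'e^{-\sigma t})
\]
exists, and
\[
\dot\Xi_F=A-\theta+\sigma\Trf[\cB]+\sigma\Tr[(2\sigma R-1)GS^{-1}].
\]
By \eqref{eq:trB}, this becomes
\begin{equation}\label{eq:Xi1}
\dot\Xi_F=A-2\sigma\Tr[GS^{-1}]+\partial_\sigma\log\Det(1-EG).
\end{equation}

The $k$-th derivatives in $\sigma$ of $\Pi Q_{11}J$ and of $(\sigma-L)S^{-1}$ lie in $\Psi^{-1-k}$. For $k\le2$, their kernels at $(\varphi_{-t}x,x)$ are $O(t^{k-2}|\log t|)$ as $t\to0$. For $k=3$, the kernels are continuous. Differentiate $\mathfrak a_\sigma(\chi'_\varepsilon e^{-\sigma t})$ three times in $\sigma$. The terms in which a derivative falls on $e^{-\sigma t}$ are $O(\varepsilon|\log\varepsilon|)$, locally uniformly in $\sigma$. Therefore,
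\[
\partial_\sigma^3A=\Tr\big[\partial_\sigma^3(Q_{11}J)\big]-2\Tr\big[\partial_\sigma^3((\sigma-L)S^{-1})\big].
\]
On the other hand, \eqref{eq:q3} gives
\[
\Tr[\partial_\sigma^3(cQ)]=\Tr[\partial_\sigma^3(Q_{11}J)]+2\Tr[\partial_\sigma^3(YS^{-1})].
\]
Since $\partial_\sigma^4\log\det S=2\Tr[\partial_\sigma^3(\sigma S^{-1})]$, equations \eqref{eq:cD} and \eqref{eq:Xi1} yield
\begin{equation}\label{eq:Xi4}
\partial_\sigma^4\Xi_F=\partial_\sigma^4\big(\log\cD-2\log\det S+\log\Det(1-EG)\big).
\end{equation}
This proves \eqref{eq:det}. The function $\det S_\sigma$ is holomorphic and has no zero on $\Re(\sigma)>0$. By Proposition \ref{prop:hol}, the right-hand side of \eqref{eq:det} is holomorphic there. \qed

\subsection{Proof of Equation (\ref{eq:absdet})}\label{sec:poly}
The function $\det H_\sigma$ is entire, and $\partial_\sigma^4\log\det H_\sigma=\Tr[\partial_\sigma^3(\dot H_\sigma H_\sigma^{-1})]$, see \cite{BFK}. We have
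\[
\dot H_\sigma H_\sigma^{-1}=cQ_\sigma-cQ_{-\sigma}+[D_{-\sigma},cQ_\sigma Q_{-\sigma}].
\]
The third derivative of the commutator is a sum of commutators of total order $-4$, so its trace vanishes. Since $(cQ_\sigma)^*=-Q_{-\sigma}c$ for real $\sigma$, the functions $|\cD(\sigma)|^2$ and $\det H_\sigma$ agree on $\bR$ up to the exponential of a polynomial. Thus \eqref{eq:absdet} holds with some real polynomial of degree at most $3$ in the exponent, and we have to show that this polynomial is odd.

By \eqref{eq:decay}, $\log|\zeta_F(\sigma)|\to0$ as $\sigma\to+\infty$. By Proposition \ref{prop:symb} (1), $\det_2(1-E_\sigma G_\sigma)\to1$. It is therefore enough to prove the following result.

\begin{prop}
As $\sigma\to+\infty$, each of the functions $\log\det H_\sigma$, $\log\det S_\sigma$ and $\Re\Trf[E_\sigma G_\sigma]$ is the sum of an odd polynomial and of $o(1)$.
\end{prop}
\begin{proof}
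By Duhamel's formula and the small time expansion of the heat kernel \cite[Chapter 2]{BGV}, for $0<t\le1$ and $\sigma\in\bR$,
\[
\Tr\big[e^{-t(\Box+\sigma V)}\big]=\sum_{k=0}^3a_k(\sigma)t^{k-3/2}+O\big(t^{5/2}(1+|\sigma|)^4e^{Ct|\sigma|}\big),
\]
where $a_k$ is a polynomial of degree at most $k$. Since $D_\sigma$ has index zero, $H_\sigma=D_\sigma^*D_\sigma$ and $H_{-\sigma}=D_\sigma D_\sigma^*$ are isospectral. So each $a_k$ is even. The Mellin transform gives
\[
\log\det H_\sigma=-\sum_{k=0}^3\Gamma(k-\tfrac32)\,a_k(\sigma)\,\sigma^{3-2k}+O(\sigma^{-1}),
\]
and only odd powers of $\sigma$ occur in the sum. The same argument applies to $S_\sigma$.

For real $\sigma$ with $|\sigma|$ large, put $g(t,\sigma)=\Re\,\tau_{G_\sigma}(t)$. Since $G_\sigma^*=G_{-\sigma}$ and $dv$ is invariant,
\begin{equation}\label{eq:even}
g(-t,-\sigma)=g(t,\sigma).
\end{equation}

We first discard the times $t\ge t_0$. By the resolvent identity, $G_\sigma-G_{\sigma_0}$ is the sum of a polynomial in $\sigma$ with coefficients in $\Psi^{-3}$ and of
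\[
(\sigma-\sigma_0)^4\,\iota\big((Q_{\sigma_0}c)^2Q_\sigma(cQ_{\sigma_0})^2\big)_{11}\iota^* .
\]
The last operator maps $H^{-2}$ to $H^2$, so it has a bounded kernel. Hence $\|G_\sigma\|_{\rm ad}=O(\sigma^4)$, and the times $t\ge t_0$ contribute $o(1)$ to $\Trf[E_\sigma G_\sigma]$.

By \eqref{eq:H}, $D_\sigma$ is elliptic with parameter $\sigma\in\bR$ \cite[Section 9]{Shu}. In a flow box, the symbol of $G_\sigma$ has an expansion $\sum_jq_j(x,\xi,\sigma)$. Here $q_j$ is a polynomial in $(\xi,\sigma)$ divided by a power of $|\xi|^2+\sigma^2$, and it is homogeneous of degree $-j$. In particular,
\[
q_j(x,-\xi,-\sigma)=(-1)^jq_j(x,\xi,\sigma).
\]
The term $q_1$ vanishes, because $\langle\alpha,*(\xi\wedge\alpha)\rangle=0$ and $\iota J=0$. The kernel of the remainder after $q_3$ is uniformly $O(|\sigma|^{-1})$.

For $|t|\le t_0$, we have $\varphi_{-t}x-x=(0,-t)$ and $U_t=1$ in a flow box. Using a partition of unity, we obtain for $0<|t|\le t_0$,
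\[
g(t,\sigma)=g_2(t,\sigma)+g_3(t,\sigma)+O(|\sigma|^{-1}),
\]
where, for $\lambda>0$,
\[
g_j(t/\lambda,\lambda\sigma)=\lambda^{3-j}g_j(t,\sigma),\qquad g_j(-t,-\sigma)=(-1)^jg_j(t,\sigma).
\]
By \eqref{eq:even}, $g_3=O(|\sigma|^{-1})$. By homogeneity, this forces $g_3=0$. In particular, $g_2(\cdot,1)$ is integrable near $0$, and
\[
\Re\Trf[E_\sigma G_\sigma]=\sigma\int_0^\infty e^{-t}g_2(t,1)dt+o(1).\qedhere
\]
\end{proof}

This finishes the proof of Theorem \ref{thm:det}, and hence of the first part of Theorem \ref{thm:1}.

\section{Proofs of the main results}\label{sec:proof}

We pass to degenerate forms in Subsection \ref{sec:deg} and take the limit $\sigma\to0$ in Subsection \ref{sec:zero}. Subsection \ref{sec:ex} treats surfaces and an example.

\subsection{Proof of the second part of Theorem \ref{thm:1}}\label{sec:deg}
Let $\alpha_j\to\alpha$ with $\alpha_j$ nondegenerate. We mark the associated objects with an index $j$.

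The bound \eqref{eq:decay} is uniform in $j$, and so is the bound on $\|G_\sigma\|_{\rm ad}$ on compact sets which avoid the poles of $Q$. Taking logarithms in \eqref{eq:det} on an interval near $\sigma_0$, with $\sigma_0$ large, we see that the polynomials $P_j$ are bounded. By \eqref{eq:det}, the functions $\zeta_{F,j}$ are locally bounded on $\Re(\sigma)>0$ away from the poles of $Q$. By the maximum principle, they are locally bounded on the whole half-plane.

By Vitali's theorem and \eqref{eq:decay}, it suffices to show that $\partial_\sigma^4\Xi_{F,j}$ converges for large real $\sigma$. Independence of the sequence then follows by interlacing two sequences.

In \eqref{eq:Xi4}, every term converges except possibly $\partial_\sigma^4(\sigma\theta_j)$. The functions $\theta_j$ are holomorphic and locally bounded near the large real $\sigma$, so it is enough to show that $\dot\theta_j$ converges. By \eqref{eq:trB}, this is equivalent to the convergence of
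\[
\Trf[\cB_j]=\int_M\left(\int_0^\infty e^{-\sigma t}\Tr\big[U_{t,j}(x)B_{t,j}(\varphi_{-t,j}\,x,x)\big]dt\right)dv_j(x).
\]
The inner integral is uniformly bounded, and small and large times contribute uniformly little. It remains to prove that it converges for almost every $x$. This is clear if $x$ is not periodic for $\alpha$.

Let $x$ be periodic for $\alpha$. After removing a set of measure zero, we may assume that $x$ is not periodic for any $\alpha_j$. We may also assume that $d\varphi_{t_*}(x)=1$ for every period $t_*$ of $x$. Indeed, the derivative of a return map is the identity at each density point of its set of fixed points.

For $t$ near $t_*$, we have $\varphi_{-t,j}\,x-x=(v_j,t_j-t)$ in a flow box for $X_j$, with $t_j\to t_*$, $v_j\to0$ and $v_j\neq0$. Decompose the kernel of $B_{t,j}$ as in \eqref{eq:hom}. The logarithmic remainder is uniformly integrable in $t$, so its contribution converges. The homogeneous part is $O(|v_j|/|w|^2)$, so it concentrates at $t=t_*$. Its contribution is
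\[
e^{-\sigma t_*}\Tr[U_{t_*}(x)]\,I(v_j)+o(1),\qquad I(v)=\int_\bR k\big(x,(v,s)\big)ds,
\]
where $k$ is the homogeneous part of the kernel of $B_{t_*}$.

The function $I$ is bounded and homogeneous of degree $0$. Away from the origin, its Fourier transform is a multiple of the restriction to $X^\perp$ of the principal symbol of $B_{t_*}$. This restriction vanishes by Proposition \ref{prop:symb} (2). Hence $I$ is constant on $\bR^2\setminus\{0\}$, and the inner integral converges. \qed

\subsection{Proof of Theorems \ref{thm:2} and \ref{thm:3}}\label{sec:zero}
Assume that the periodic points of $\alpha$ have measure zero, and approximate $\alpha$ by nondegenerate forms. By Theorem \ref{thm:1} and Proposition \ref{prop:ret} (1), all the factors in \eqref{eq:absdet} other than the exponential converge. For large $\sigma$, their limits are nonzero, so the coefficients $b_1,b_3$ converge too. Thus \eqref{eq:absdet} holds for $\alpha$.

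If $F$ is acyclic, then $D_0$ and $\Box_0$ are invertible. By \eqref{eq:T} and \eqref{eq:H},
\[
\lim_{\sigma\to0}\frac{\det(H_\sigma)^{1/2}}{\det(S_\sigma)^2}=\frac{\det(\Box_1)^{1/2}\det(\Box_0)^{1/2}}{\det(\Box_0)^2}=T(F).
\]
Together with \eqref{eq:absdet} and Proposition \ref{prop:ret} (2), this gives \eqref{eq:main}.

Now let $M$ be a rational homology sphere and $F=\bC$. The plane $\mathcal V$ spanned by $(\alpha,0)$ and $(0,1)$ is stable under $D_\sigma$ and its adjoint. In this basis,
\[
D_\sigma|_{\mathcal V}=\begin{pmatrix}1&-\sigma\\ \sigma&0\end{pmatrix}.
\]
On $\mathcal V^\perp$, the operator $D_0$ is invertible. The upper left entry of the inverse of the above matrix is zero. Hence $G_\sigma$ vanishes on the constants for $\sigma\neq0$, and it extends holomorphically to $\sigma=0$. Its value there is the operator used to define $\Lambda^\circ$. Moreover, as $\sigma\to0$,
\[
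\det(H_\sigma)^{1/2}\sim\sigma^2\det(\Box_1)^{1/2}\,{\det}'(\Box_0)^{1/2},\qquad\det(S_\sigma)^2\sim\sigma^4\,{\det}'(\Box_0)^2 .
\]
By \eqref{eq:absdet} and Proposition \ref{prop:ret} (2),
\[
\lim_{\sigma\to0^+}\sigma^2|\zeta_\bC(\sigma)|=T(\bC)\,|\det(1-\Lambda^\circ)| .
\]
The Cheeger--M\"uller theorem \cite{Ch,Mu} gives $T(\bC)=|H_1(M,\mathbf Z)|/\vol(M)$, and \eqref{eq:qhs} follows. If the flow is ergodic, then $\cI_\bC$ consists of the constants, on which $\Lambda^\circ$ vanishes. \qed

\subsection{Surfaces and toric domains}\label{sec:ex}
\begin{proof}[Proof of Corollary \ref{cor:surf}]
Let $g$ be the metric on $\Sigma$, let $\kappa\le0$ be its curvature, and let $\overline\kappa<0$ be the mean value of $\kappa$. Solve $\Delta\psi=\kappa-\overline\kappa$, where $\Delta$ is the nonpositive Laplacian. For $0<\varepsilon<1$, the metric $e^{2\varepsilon\psi}g$ has curvature
\[
e^{-2\varepsilon\psi}\big((1-\varepsilon)\kappa+\varepsilon\overline\kappa\big)<0 .
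\]
So its Liouville form is nondegenerate. It has exactly one closed geodesic in each nontrivial free homotopy class, and $\epsilon_\gamma=-1$ for all of them.

As $\varepsilon\to0$, the ratios of the lengths to those for $g$ tend uniformly to $1$. In each class, the closed geodesics accumulate on closed geodesics of $g$. The latter form a connected family, so the conjugacy class of the holonomy is eventually the one for $g$. For $\Re(\sigma)\gg1$, the zeta functions therefore converge to the product in the statement. By Theorem \ref{thm:1}, this product is $\zeta_F$.

The closed geodesics of $g$ in a given class are parallel to one another, so they fill a set of dimension at most $2$ in the unit tangent bundle. The periodic points thus have measure zero, and Theorem \ref{thm:2} applies.
\end{proof}

\begin{re}\label{re:toric}
Let $M\simeq\mathbb S^3$ be the boundary of a smooth convex toric domain in $\bC^2$ whose moment curve has nonzero curvature. Assume that the two axis orbits, of periods $\ell_1$ and $\ell_2$, are nondegenerate together with their iterates. The other closed orbits lie on Morse--Bott tori, and finitely many of these occur below any given period.

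A standard perturbation replaces each such torus by two orbits with opposite indices and nearly equal periods. By the uniform bound \eqref{eq:exp}, we get $\zeta_\bC(\sigma)=\prod_{i=1,2}(1-e^{-\sigma\ell_i})^{-1}$. Theorem \ref{thm:3} then gives
\[
|\det(1-\Lambda^\circ)|=\frac{\vol(M)}{\ell_1\ell_2}>1 .
\]
So the asymptotic linking operator does contribute for flows which are not ergodic.
\end{re}

\end{document}
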